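\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inte}{\operatorname{int}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Quasisymmetric rigidity of Bedford--McMullen carpets\\ and generalised Sierpi\'nski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Banaji and Kolossv\'ary used the intermediate dimensions to distinguish Bedford--McMullen carpets up to bi-Lipschitz equivalence, and Banaji's thesis asks for an explicit necessary and sufficient condition. We give one for all carpets which contain the boundary of the unit square and are homeomorphic to the Sierpi\'nski carpet. In fact, we prove that every quasisymmetric homeomorphism between two such carpets is a symmetry of the square. The grids and the patterns of holes are arbitrary.
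\smallbreak
\noindent The theorem also holds on square grids. It therefore gives the quasisymmetric classification of all planar generalised Sierpi\'nski carpets, and contains the rigidity theorems of Bonk and Merenkov for the standard square carpets.
\end{abstract}

\section{Introduction}

\subsection{Carpets and the classification problem}

A basic use of fractal dimensions is to show that two sets are geometrically different. Hausdorff and box dimension are preserved by bi-Lipschitz maps, and so are the intermediate dimensions which lie between them. It is natural to ask how much of the geometry of a set such invariants miss, and what a complete invariant looks like. Self-affine carpets are the standard testing ground.

Fix integers $n\geq m\geq 2$ and a non-empty \emph{digit set} $D\subseteq\{0,\dotsc,m-1\}\times\{0,\dotsc,n-1\}$, and let
\[
S_{(i,j)}(x,y)=\Big(\frac{x+i}{m},\frac{y+j}{n}\Big).
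\]
The unique non-empty compact set satisfying $\Lambda=\bigcup_{d\in D}S_d(\Lambda)$ will be called a \emph{grid carpet} on the $m\times n$ grid. If $m<n$ then $\Lambda$ is a Bedford--McMullen carpet \cite{Bed,McM}, and if $m=n$ then it is self-similar.

A homeomorphism $f$ between subsets of the plane is \emph{quasisymmetric} if there is a homeomorphism $\eta\colon[0,\infty)\to[0,\infty)$ such that
\[
\frac{|f(a)-f(b)|}{|f(a)-f(c)|}\leq\eta\Big(\frac{|a-b|}{|a-c|}\Big)
\]
for all distinct points $a,b,c$. Inverses and compositions of such maps are quasisymmetric, and so is every bi-Lipschitz map; see \cite[Chapter~10]{Hei}. Quasisymmetric maps can change dimension, so the quasisymmetric classification is in general much coarser than the bi-Lipschitz one.

\subsection{Previous results}

Banaji and Kolossv\'ary \cite{BK}, \cite[Chapter~5]{Ban} calculated the intermediate dimensions of Bedford--McMullen carpets. They deduced that bi-Lipschitz equivalent carpets with non-uniform fibres can be defined on a common grid, and that their uniform Bernoulli measures have the same multifractal spectrum. This extended a result of Rao, Yang and Zhang \cite{RYZ} for totally disconnected carpets. These invariants depend only on the grid and on the numbers of digits in the columns. The problem of finding an explicit necessary and sufficient condition for bi-Lipschitz equivalence is posed in \cite[Section~5.2.3]{Ban}; see also the survey \cite{RRW}. Further invariants appear in \cite{RXZ}. The classification results of \cite{LLM,YZ} concern totally disconnected carpets, and Rao and Zhu \cite{RZ} discuss the difficulty of going beyond that case, even when $m=n$.

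Algom and Hochman \cite{AH} proved rigidity results for similarities which map a Bedford--McMullen carpet into itself. K\"aenm\"aki, Ojala and Rossi \cite{KOR} showed that quasisymmetric maps between certain horizontal self-affine carpets preserve dimension. Neither result identifies the bi-Lipschitz maps between two carpets.

For $m=n$, the main results concern the standard carpets $S_p$, obtained by removing the central digit from the $p\times p$ grid, $p$ odd. Bonk and Merenkov \cite{BM1} proved that these are pairwise quasisymmetrically inequivalent, and that every quasisymmetry of $S_3$ is an isometry. They later proved the latter statement for every $S_p$ \cite{BM2}, and Zeng and Su \cite{ZS} treated another family of symmetric carpets with square holes. We know of no earlier theorem for a general pattern of holes.

\subsection{Summary of results}

Our main result, Theorem~\ref{t:main}, says that for a large class of grid carpets the only quasisymmetric maps are the obvious ones. For this class, the complete invariant is the digit set itself (Corollary~\ref{c:class}). We do not classify all Bedford--McMullen carpets: Example~\ref{e:island} shows that rigidity fails without a topological hypothesis.

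The proof exploits straight rows of small cells. The carpet is periodic along such a row, and we show that the image of the row is periodic too. As the cells shrink, this forces the map to be affine on a line segment. Section~\ref{s:prelim} reduces the theorem to this property. Section~\ref{s:affine} establishes it for $m<n$ by an elementary count of holes. Section~\ref{s:similar} establishes it for $m=n$, using Bonk's uniformisation theorem and Merenkov's theory of Schottky maps. The idea of using these two tools to extract a functional equation from a sequence of blow-ups is due to Bonk, Lyubich and Merenkov \cite{BLM}, and is also used in \cite{BM2}. What we add is a continuation lemma which transports such an equation along an arbitrarily long row of cells.

\section{Results and examples}

\subsection{Main result: rigidity}

Write $R=[0,1]^2$.

\begin{definition}
A grid carpet is \emph{framed} if it contains $\partial R$ and is homeomorphic to the Sierpi\'nski carpet.
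\end{definition}

Lemma~\ref{l:framed} shows that this can be read off from the first stage of the construction: the removed region must consist of Jordan polygons whose closures are disjoint from each other and from $\partial R$. The polygons can have any shape, and no symmetry is required. In particular, all generalised Sierpi\'nski carpets in the plane, in the sense of Barlow and Bass \cite{BB}, are framed.

\begin{theorem}\label{t:main}
Let $\Lambda$ and $\Lambda'$ be framed carpets on the $m\times n$ and $m'\times n'$ grids, where $m\leq n$ and $m'\leq n'$. Then every quasisymmetric homeomorphism $f\colon\Lambda\to\Lambda'$ is the restriction of a Euclidean isometry of $R$ onto itself. If $m<n$, then $m'<n'$ and $f$ is one of the maps
\[
(x,y)\mapsto(x,y),\quad (1-x,y),\quad (x,1-y),\quad (1-x,1-y).
\]
\end{theorem}

\subsection{Classification}

Let $D^{(p)}$ be the digit set of the $p$-th iterate of the system, which defines $\Lambda$ on the $m^p\times n^p$ grid. A \emph{symmetry of the grid} is an isometry of $R$ which permutes the grid rectangles. There are four if $m<n$ and eight if $m=n$.

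\begin{corollary}\label{c:class}
For framed carpets $\Lambda,\Lambda'$ with digit sets $D,D'$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\Lambda$ and $\Lambda'$ are quasisymmetrically equivalent;
\item[(ii)] $\Lambda$ and $\Lambda'$ are bi-Lipschitz equivalent;
\item[(iii)] there are $p,q\in\mathbb N$ with $m^p=(m')^q$ and $n^p=(n')^q$, and some symmetry of this common grid takes $D^{(p)}$ to $(D')^{(q)}$.
\end{enumerate}
It suffices to test (iii) for the smallest such $p,q$. Moreover, the group of quasisymmetric self-maps of $\Lambda$ is the group of symmetries of the grid which preserve $D$.
\end{corollary}

This solves the problem from \cite[Section~5.2.3]{Ban} for framed carpets. It also gives a positive answer, for these carpets, to the question in \cite[Section~5.2.5]{Ban} of whether equivalent carpets on the same grid have the same column parameters. Taking $\Lambda=S_p$ and $\Lambda'=S_q$ in Theorem~\ref{t:main} recovers the results of \cite{BM1,BM2} quoted above.

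\subsection{Illustrative examples}

\begin{example}
On the $3\times5$ grid, let $\Lambda$ omit only the digit $(1,1)$, and let $\Lambda'$ omit only $(1,2)$. Both have column counts $(5,4,5)$, so their intermediate dimensions and multifractal spectra agree \cite{BK}. They are also homeomorphic. By Corollary~\ref{c:class} they are not even quasisymmetrically equivalent.

More generally, let $3\leq m<n$, $u=\lfloor (m-1)/2\rfloor$ and $v=\lfloor(n-1)/2\rfloor$. Among the digits with both coordinates odd which are not on the border of the grid, omit $\lceil v/2\rceil$ from each of the $u$ available columns. This gives at least $\frac14\binom{v}{\lceil v/2\rceil}^{u}$ pairwise inequivalent framed carpets with the same intermediate dimensions.
\end{example}

\begin{example}\label{e:island}
On the $5\times7$ grid, let $D$ consist of the border digits and the central digit $(2,3)$. The carpet contains $\partial R$, but $S_{(2,3)}(\Lambda)$ lies at positive distance from the rest of it. Reflecting this piece in the line $y=1/2$, and fixing all other points, gives a bi-Lipschitz self-map which is not affine.
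\end{example}

We do not know whether the other hypothesis is needed.

\begin{question}
Does Theorem~\ref{t:main} hold for all grid carpets homeomorphic to the Sierpi\'nski carpet?
\end{question}

\section{Notation and preliminaries}\label{s:prelim}

Primes denote objects belonging to $\Lambda'$. The constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on the two carpets and on $f$, but not on the level.

\subsection{Cells and holes}

We use Whyburn's characterisation \cite{Why}. A compact subset of the sphere is homeomorphic to the Sierpi\'nski carpet if and only if it has empty interior and its complement is a union of Jordan domains with pairwise disjoint closures and diameters tending to $0$. The boundaries of these domains are the \emph{peripheral circles}. They are exactly the Jordan curves in the carpet whose removal does not disconnect it, so homeomorphisms between carpets preserve them.

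A \emph{grid rectangle of level $k$} is a closed rectangle of the lattice $m^{-k}\mathbb Z\times n^{-k}\mathbb Z$. For $w=d_1\dotsb d_k\in D^k$ write $S_w=S_{d_1}\circ\dotsb\circ S_{d_k}$. We call the grid rectangle $S_w(R)$ a \emph{cell} of level $k$.

\begin{lemma}\label{l:framed}
A grid carpet is framed if and only if $R\setminus\bigcup_{d\in D}S_d(R)$ is a non-empty union of Jordan domains $P_1,\dotsc,P_N$ whose closures are pairwise disjoint and lie in $(0,1)^2$.
\end{lemma}

\begin{proof}
Either condition forces $D$ to contain every digit on the border of the grid. Then $\partial R\subset\Lambda$, so $\Lambda$ contains the boundary of every cell. Hence the bounded components of the complement of $\Lambda$ are the images under the maps $S_w$ (including the identity) of the components of $R\setminus\bigcup_{d}S_d(R)$. Now apply Whyburn's characterisation.
\end{proof}

From now on all carpets are framed. For $w\in D^k$ we call $S_w(P_i)$ a \emph{hole of level $k$}, and $S_w(R)$ \emph{its cell}. The following facts will be used repeatedly.

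\begin{enumerate}
\item[(F1)] We have $\partial S_w(R)\subset\Lambda\cap S_w(R)=S_w(\Lambda)$. A grid rectangle is a cell if and only if its interior meets $\Lambda$. A complementary component of $\Lambda$ which meets the interior of a cell has closure inside that interior.

\item[(F2)] A hole of level $k$ is a polygon whose edges lie in the grid of level $k+1$. Its width is in $[m^{-k-1},m^{-k})$, its height is in $[n^{-k-1},n^{-k})$, and its perimeter is $\lesssim m^{-k}$. Thus two holes with the same projection to one of the axes have the same level, and their cells have the same projection to that axis.

\item[(F3)] Any two cells of level $1$ are joined by a chain of such cells in which consecutive members share a side. This is because $(0,1)^2\setminus\bigcup_i\overline{P_i}$ is connected, and stays connected when the grid vertices are removed.

\item[(F4)] The cells of a given level which contain a given point are joined by such a chain among themselves. Otherwise exactly two cells would meet diagonally at a vertex. All four sides at that vertex would then lie on peripheral circles, which is impossible for disjoint Jordan curves.
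\end{enumerate}

\subsection{Rails}

Consider a rectangle formed by one or more consecutive cells of level $k$ in a row. We call its top and bottom sides \emph{horizontal rails}. Using columns, and left and right sides, we define \emph{vertical rails}. Since $D$ contains all border digits, for every $\ell\geq k$ the grid rectangles of level $\ell$ which lie in this rectangle and abut a given rail $e$ are all cells. We call them the \emph{cells of level $\ell$ along $e$}. They are consecutive translates of one another.

The next lemma shows that it is enough to understand $f$ on rails.

\begin{lemma}\label{l:prop}
Let $u\colon\Lambda\to\mathbb R^d$ be continuous and affine on every rail. If $u$ agrees on $\partial R$ with an affine map $L$, then $u=L$ on $\Lambda$.
\end{lemma}

\begin{proof}
Subtracting $L$, assume that $u=0$ on $\partial R$. Suppose $u$ vanishes on the boundary of a cell $Q$ of level $k$, and consider the cells of level $k+1$ in $Q$.

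The top of their bottom row and the right side of their left column are rails with endpoints in $\partial Q$. So $u$ vanishes on the boundary of the bottom left cell. Next suppose $Q_1$ and $Q_2$ share a side and $u=0$ on $\partial Q_1$. The two sides of $Q_1\cup Q_2$ perpendicular to the common side are rails. On each, $u$ is affine and vanishes on one half, so it vanishes throughout. The remaining side of $Q_2$ is a rail with zero values at its endpoints. Hence $u=0$ on $\partial Q_2$.

By (F3) and induction, $u$ vanishes on the boundary of every cell, and these boundaries are dense in $\Lambda$.
\end{proof}

\section{Proof in the self-affine case}\label{s:affine}

Throughout this section $m<n$, and $f=(g,h)\colon\Lambda\to\Lambda'$ is $\eta$-quasisymmetric. With at most one exception, each hole $H$ of $\Lambda$ satisfies $f(\partial H)=\partial H^*$ for a hole $H^*$ of $\Lambda'$, and the same is true for $f^{-1}$. We only consider holes of large level, so the exceptions play no role.

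\subsection{Levels of holes}

We first show that $f$ nearly preserves the width and height of every hole.

\begin{prop}\label{p:levels}
We have $m'<n'$, and $f$ is bi-Lipschitz. If $H$ has level $k$ and $H^*$ has level $k'$, then
\begin{equation}\label{e:levels}
(m')^{-k'}\asymp m^{-k}\qquad\text{and}\qquad (n')^{-k'}\asymp n^{-k}.
\end{equation}
\end{prop}

\begin{proof}
The idea is that the eccentricity of a thin hole counts its well separated bottlenecks, and $f$ cannot reduce this number much.

Take a maximal vertical run of grid rectangles of level $k+1$ in $\overline H$. This gives an open interval $I$ of length $m^{-k-1}$ and heights $y_1<y_2\leq y_1+n^{-k}$ with $I\times\{y_1,y_2\}\subset\partial H$. For $x$ in the middle third of $I$, let $a_x=(x,y_1)$ and $b_x=(x,y_2)$. Each of the two arcs of $\partial H$ from $a_x$ to $b_x$ contains a point $c$ with $|c-a_x|\geq m^{-k-1}/3$. If $k$ is so large that $\eta(3m(m/n)^k)<1$, then $|f(c)-f(a_x)|>|f(b_x)-f(a_x)|$.

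Now let $a,b\in\partial H^*$ satisfy $|a-b|<(n')^{-k'-1}$. They lie on equal or consecutive edges of the grid of level $k'+1$, so one of the arcs between them stays within distance $|a-b|$ of $a$. Comparing with the previous paragraph gives
\[
|f(a_x)-f(b_x)|\geq (n')^{-k'-1}.
\]
Choose $\gtrsim(n/m)^k$ values of $x$ spaced $n^{-k}$ apart. For distinct ones $x,\tilde x$ we have $|a_x-b_x|\leq|a_x-a_{\tilde x}|$, so $|f(a_x)-f(a_{\tilde x})|\geq(n')^{-k'-1}/\eta(1)$. These points lie on a curve of length $\lesssim(m')^{-k'}$. Therefore $(n/m)^k\lesssim(n'/m')^{k'}$.

Letting $k\to\infty$ shows that $m'<n'$. The same argument then applies to $f^{-1}$, so
\begin{equation}\label{e:ecc}
(n/m)^k\asymp(n'/m')^{k'}.
\end{equation}
Thus $k'=\kappa k+O(1)$ for a constant $\kappa>0$, and $(m')^{-k'}\asymp m^{-\alpha k}$ for a constant $\alpha>0$.

Let $z,w\in\Lambda$ with $m^{-k-1}<|z-w|\leq m^{-k}$ and $k$ large. A cell of level $k$ containing $z$ contains a hole $H$ of level $k$. This hole has diameter $\asymp|z-w|$ and lies within distance $\lesssim|z-w|$ of $z$. By quasisymmetry,
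\[
|f(z)-f(w)|\asymp\diam H^*\asymp|z-w|^\alpha .
\]
By compactness this holds for all $z,w\in\Lambda$. A H\"older map of exponent greater than $1$ is constant on line segments, and both carpets contain line segments. Applying this to $f$ and $f^{-1}$ gives $\alpha=1$. This proves the first estimate in \eqref{e:levels}, and the second follows from \eqref{e:ecc}.
\end{proof}

\subsection{The images of rails}

The next lemma turns an approximate statement into an exact one. It is where the inequality $m<n$ gives rigidity.

\begin{lemma}\label{l:lattice}
For each $A>0$ the following holds for all large $k$. If $H_1,H_2$ are holes of level $k$ with the same projection to the $x$-axis, and their distance is at most $An^{-k}$, then $H_1^*$ and $H_2^*$ have the same projection to the $x$-axis. The corresponding statement holds for $f^{-1}$.
\end{lemma}

\begin{proof}
The Hausdorff distance between $\partial H_1$ and $\partial H_2$ is at most $(A+2)n^{-k}$. So the corresponding endpoints of the projections of $H_1^*$ and $H_2^*$ differ by $\lesssim(A+2)n^{-k}$. By (F2) and \eqref{e:levels}, all these endpoints lie in a lattice $(m')^{-j}\mathbb Z$ with $(m')^{-j}\gtrsim m^{-k}$. Since $m<n$, they coincide when $k$ is large. The situation is symmetric in the two carpets.
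\end{proof}

\begin{lemma}\label{l:directions}
The function $h$ is constant on horizontal rails, and $g$ is constant on vertical rails. For every cell $Q$ of level $\ell$,
\begin{equation}\label{e:osc}
\diam g(\Lambda\cap Q)\lesssim m^{-\ell}\qquad\text{and}\qquad\diam h(\Lambda\cap Q)\lesssim n^{-\ell}.
\end{equation}
\end{lemma}

\begin{proof}
Let $e$ be a horizontal rail, and suppose the Lipschitz function $h|_e$ has derivative $\lambda$ at $z$. Take a cell of level $\ell$ along $e$ which contains $z$, and a hole $H$ of level $\ell$ in it. Let $e_\ell$ be the part of $e$ lying directly above or below $H$. It has length at least $m^{-\ell-1}$, and lies within distance $m^{-\ell}$ of $z$. Each of its points is within distance $n^{-\ell}$ of $\partial H$, and $H^*$ has height $\lesssim n^{-\ell}$. So $h$ varies by $O(n^{-\ell})=o(m^{-\ell})$ on $e_\ell$. Letting $\ell\to\infty$ gives $\lambda=0$. Hence $h$ is constant on $e$.

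Every point of a cell of level $\ell$ is within distance $n^{-\ell}$ of its bottom side, so \eqref{e:osc} follows.

Now let $e$ be a vertical rail. Choose a hole of level $\ell$ in one of the cells of level $\ell$ along $e$, and take its translates in all the others. For large $\ell$, Lemma~\ref{l:lattice} shows that their images have a common projection to the $x$-axis. By \eqref{e:osc}, $\diam g(e)\lesssim m^{-\ell}$. Since $\ell$ is arbitrarily large, $g$ is constant on $e$.
\end{proof}

\subsection{Counting holes}

Fix one of the two coordinate directions. Let $t$ be the coordinate in that direction and $s$ the other coordinate. We call two holes of the same carpet \emph{aligned} if they have the same projection to the $s$-axis. Consider the following condition.

\begin{enumerate}
\item[(A)] For each $A>0$, any two aligned holes of sufficiently large level in either carpet, whose distance is at most $A$ times the $t$-length of their cells, correspond under $f$ to aligned holes of the other carpet.
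\end{enumerate}

Lemma~\ref{l:lattice} says that (A) holds for the vertical direction.

\begin{lemma}\label{l:count}
If (A) holds for a direction, then $f$ is affine on every rail in that direction.
\end{lemma}

\begin{proof}
The idea is to count a periodic family of holes along the rail in two ways.

Let $e$ be such a rail, identified with an interval using the coordinate $t$. By Lemma~\ref{l:directions}, $s\circ f$ is constant on $e$. So $\phi=t\circ f|_e$ is monotone and bi-Lipschitz. Fix a compact interval $e_0$ in the interior of $e$. Let $\ell$ be large, let $Q_1,\dotsc,Q_r$ be the cells of level $\ell$ along $e$, and let $\epsilon$ be their $t$-length. For a hole $H$, write $t(H)$ for the midpoint of its projection to the $t$-axis.

Choose a hole of level $\ell$ in $Q_1$, and let $\mathcal H$ be the set of holes in $Q_1\cup\dotsb\cup Q_r$ aligned with it. Each $Q_i$ contains the same number $a$ of them, where $1\leq a\leq mn$. By (A), the holes $H^*$ with $H\in\mathcal H$ are all aligned. Let $\mathcal H'$ be the set of \emph{all} holes of $\Lambda'$ aligned with them. By (F2), the members of $\mathcal H'$ have a common level $\ell'$, and by \eqref{e:levels} their cells have $t$-length $\asymp\epsilon$. By \eqref{e:osc},
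\begin{equation}\label{e:position}
t(H^*)=\phi(t(H))+O(\epsilon)\qquad\text{for }H\in\mathcal H.
\end{equation}
In particular, every point of $\phi(e)$ is within $O(\epsilon)$ of some $t(H^*)$ with $H\in\mathcal H$.

\smallskip\noindent\textbf{Claim 1:} If $G\in\mathcal H'$ and $t(G)\in\phi(e_0)$, then $G=H_1^*$ for some $H_1\in\mathcal H$.

\smallskip\noindent Choose $H\in\mathcal H$ with $|t(H^*)-t(G)|=O(\epsilon)$. Then $t(H)$ is within $O(\epsilon)$ of $e_0$. Since $G$ and $H^*$ are aligned, their boundaries are at Hausdorff distance $O(\epsilon)$. By (A), $G=H_1^*$ for a hole $H_1$ aligned with $H$. As $f^{-1}$ is Lipschitz, $|t(H_1)-t(H)|=O(\epsilon)$, so $t(H_1)\in e$ for large $\ell$. By (F2), $H_1$ lies in one of the $Q_i$.

\smallskip\noindent\textbf{Claim 2:} The family $\mathcal H'$ is periodic along $\phi(e)$, with a period $\tau\asymp\epsilon$.

\smallskip\noindent Consider the grid rectangles of $\Lambda'$ of level $\ell'-C$ whose $s$-projection contains that of the members of $\mathcal H'$, and whose $t$-projection lies in $\phi(e)$. Let $\tau$ be their $t$-length. If the constant $C$ is large enough, then by \eqref{e:position} the interior of each $t$-projection contains $t(G)$ for some $G\in\mathcal H'$. The rectangle then contains $G$, so it is a cell. These cells are consecutive translates in the $t$-direction. By (F1), each contains the same number $a'$ of members of $\mathcal H'$, and $1\leq a'=O(1)$.

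\smallskip
Now take $t_1<t_2$ in $e_0$. Then
\begin{align*}
\#\{\,H\in\mathcal H:t(H)\in[t_1,t_2]\,\}&=\frac{a}{\epsilon}(t_2-t_1)+O(1),\\
\#\{\,G\in\mathcal H':t(G)\in\phi([t_1,t_2])\,\}&=\frac{a'}{\tau}|\phi(t_2)-\phi(t_1)|+O(1).
\end{align*}
An interval of length $O(\epsilon)$ accounts for $O(1)$ members of either family. So by Claim~1 and \eqref{e:position}, the two counts differ by $O(1)$. Therefore
\[
|\phi(t_2)-\phi(t_1)|=\lambda_\ell(t_2-t_1)+O(\epsilon),\qquad\text{where }\lambda_\ell=\frac{a\tau}{a'\epsilon}\asymp1 ,
\]
and $\lambda_\ell$ does not depend on $t_1,t_2$. Let $\ell\to\infty$ along a subsequence on which $\lambda_\ell$ converges. Since $\phi$ is monotone, it is affine on $e_0$, and hence on $e$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{t:main} when $m<n$]
By Lemmas~\ref{l:lattice}, \ref{l:directions} and~\ref{l:count}, $h$ is affine on vertical rails and constant on horizontal rails. In particular, on $\partial R$ it agrees with an affine function of $y$. By Lemma~\ref{l:prop} it does so on all of $\Lambda$. Both carpets project onto $[0,1]$, so $h=y$ or $h=1-y$.

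It follows that two holes have the same projection to the $y$-axis if and only if their images do. Thus (A) also holds for the horizontal direction. Lemma~\ref{l:count} shows that $g$ is affine on horizontal rails, and it is constant on vertical rails. As before, $g=x$ or $g=1-x$.
\end{proof}

\section{Proof in the self-similar case}\label{s:similar}

Now let $m=n$. If we had $m'<n'$, then Proposition~\ref{p:levels} applied to $f^{-1}$ would give $m<n$. So $m'=n'$. We identify the plane with $\mathbb C$.

\subsection{Results on round carpets}

A carpet is \emph{round} if its peripheral circles are geometric circles. The peripheral circles are \emph{uniformly relatively separated} if the distance between any two is at least a fixed multiple of the smaller of their diameters. A carpet is \emph{locally porous} if every small ball centred on it meets a peripheral circle of comparable diameter, with locally uniform constants.

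\begin{theorem}[Bonk {\cite[Proposition~5.1 and Theorem~1.1]{Bon}}]\label{t:bonk}
Let $T$ be a Sierpi\'nski carpet in the sphere whose peripheral circles are uniform quasicircles. Every quasisymmetric embedding of $T$ in the sphere extends to a quasiconformal homeomorphism of the sphere, which may reverse orientation. If the peripheral circles are also uniformly relatively separated, then some quasiconformal homeomorphism of the sphere takes $T$ to a round carpet.
\end{theorem}

Given carpets $T,T'\subset\mathbb C$ and an open set $\Omega\subset\mathbb C$, we call $F\colon\Omega\to\mathbb C$ \emph{admissible from $T$ to $T'$} if it is an orientation-preserving quasiconformal embedding with $F^{-1}(T')=T\cap\Omega$.

\begin{theorem}[Merenkov \cite{Mer1,Mer2}]\label{t:mer}
Let $T,T'\subset\mathbb C$ be locally porous round carpets of zero area, and let $\Omega$ be open with $T\cap\Omega$ connected.
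\begin{enumerate}
\item[(i)] Two admissible maps on $\Omega$ from $T$ to $T'$ which agree on a non-empty relatively open subset of $T\cap\Omega$ agree on $T\cap\Omega$.
\item[(ii)] Suppose some admissible map on $\Omega$ from $T$ to $T$ fixes a point of $T\cap\Omega$ but is not the identity on $T\cap\Omega$. If admissible maps $F_j$ on $\Omega$ from $T$ to $T'$ converge locally uniformly to an admissible map $F$, then $F_j=F$ on $T\cap\Omega$ for all large $j$.
\end{enumerate}
\end{theorem}

Merenkov states these results for Schottky maps, which are local homeomorphisms between the carpets with a continuous non-zero complex derivative. Admissible maps restrict to Schottky maps by \cite[Theorem~1.2]{Mer1}. Part (i) is then \cite[Corollary~4.2]{Mer2}. Part (ii) is \cite[Theorem~5.2]{Mer2}, since the derivative at the fixed point differs from $1$ by \cite[Theorem~4.1]{Mer2}. The results are used in the same way in \cite{BLM}.

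These theorems apply to our carpets. The peripheral circles of $\Lambda$ are similar to finitely many Jordan polygons, so they are uniform quasicircles. A hole of level $k$ is at distance at least $n^{-k-1}$ from $\partial R$ and from all other holes of level at most $k$, which gives uniform relative separation. Also $\Lambda$ has zero area, and it is locally porous because every cell contains a hole of its own level. Quasiconformal homeomorphisms of the sphere preserve the last two properties. The same applies to $\Lambda'$. After conjugating by the maps from Theorem~\ref{t:bonk}, normalised to preserve orientation and fix $\infty$, we see that \emph{Theorem~\ref{t:mer} holds with $T,T'\in\{\Lambda,\Lambda'\}$.}

Extend $f$ to a quasiconformal homeomorphism of the sphere. Replacing $\Lambda'$ by its mirror image if necessary, we assume that $f$ preserves orientation. It is finite and quasisymmetric on a neighbourhood of $\Lambda$.

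Removing a peripheral circle does not disconnect a carpet. So by (F1), each carpet has connected intersection with the interior of any one of its cells. The same then holds for the interior of a row or column of consecutive cells, because each common side lies in the closures of the pieces on both sides of it.

\subsection{Two lemmas}

A \emph{grid homothety} is a map $\alpha(\zeta)=(n')^a\zeta+b$, where $a\in\mathbb Z$ and both coordinates of $b$ lie in $\mathbb Z[1/n']$. These maps form a group, and each takes grid squares of $\Lambda'$ of large level to grid squares. If $Q$ and $\alpha(Q)$ are both cells, then $\alpha(\Lambda'\cap Q)=\Lambda'\cap\alpha(Q)$ by (F1).

The first lemma says that, up to grid homotheties, $f$ has only finitely many blow-ups.

\begin{lemma}\label{l:finite}
For all sufficiently long words $w$ there are grid homotheties $\psi_w$ such that the maps $F_w=\psi_w\circ f\circ S_w$ have only finitely many distinct restrictions to $\Lambda$.
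\end{lemma}

\begin{proof}
A \emph{window} of level $k$ is an open square of side $2(n')^{-k}$ centred at a vertex of the grid of level $k$ for $\Lambda'$. Its \emph{pattern} records which of its four quarters are cells. For each pattern which occurs, fix one model window. Any window $W$ is taken to its model by a grid homothety $\psi$, and $\psi(\Lambda'\cap W)=\Lambda'\cap\psi(W)$.

For a long word $w$, choose $k$ with $(n')^{-k-1}\leq2\diam f(S_w(R))<(n')^{-k}$. Then $f(S_w(R))$ lies in a window of level $k$, and we let $\psi_w$ take this window to its model. Each $F_w$ is admissible on $U=(0,1)^2$ from $\Lambda$ to $\Lambda'$. The maps $F_w|_R$ are uniformly quasisymmetric, and their images lie in a bounded set and have diameters bounded below.

Suppose that $F_{w_1},F_{w_2},\dotsc$ have pairwise distinct restrictions to $\Lambda$. After passing to a subsequence, they converge uniformly on $R$ to an orientation-preserving quasisymmetric embedding $F$ (see \cite[Chapter~10]{Hei}). We check that $F$ is admissible on $U$. Certainly $F(\Lambda)\subset\Lambda'$. If $H$ is a hole of $\Lambda$, then the sets $F_{w_j}(H)$ are holes of $\Lambda'$ with diameters bounded below. There are only finitely many such holes, so one of them, $G$, occurs infinitely often. Then $F(\partial H)=\partial G$, so $F(H)=G$ is disjoint from $\Lambda'$. Thus $F^{-1}(\Lambda')\cap U=\Lambda\cap U$.

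The map $S_{(0,1)}\circ S_{(1,0)}$ is admissible on $U$ from $\Lambda$ to itself. It is a strict contraction, and it fixes the point $\big(\frac{1}{n^2-1},\frac{n}{n^2-1}\big)\in\Lambda\cap U$. By Theorem~\ref{t:mer}~(ii), $F_{w_j}=F$ on $\Lambda\cap U$ for all large $j$, and so on $\Lambda$ by continuity. This is a contradiction.
\end{proof}

The second lemma is a continuation principle. It does not follow at once from Theorem~\ref{t:mer}~(i), because the homothety is not assumed to preserve $\Lambda'$ throughout the domain.

\begin{lemma}\label{l:continue}
Let $G$ be admissible on $\Omega$ from $\Lambda'$ to itself, with $\Lambda'\cap\Omega$ connected, and let $\alpha$ be a grid homothety. If $G=\alpha$ on a non-empty relatively open subset of $\Lambda'\cap\Omega$, then $G=\alpha$ on $\Lambda'\cap\Omega$.
\end{lemma}

\begin{proof}
Let $Z$ be the relative interior of the set of points of $\Lambda'\cap\Omega$ where $G=\alpha$. It suffices to show that $Z$ is relatively closed. Let $z\in\overline Z\cap\Omega$. Choose $k$ so large that the cells of level $k$ containing $z$ lie in $\Omega$ and are mapped by $\alpha$ to grid squares. The union of these cells contains a neighbourhood of $z$ in $\Lambda'$, so $Z$ meets the interior of one of them, say $Q$.

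The interior of $\alpha(Q)$ then meets $\Lambda'$, so $\alpha(Q)$ is a cell and $\alpha$ is admissible on $\inte Q$. By Theorem~\ref{t:mer}~(i) and continuity, $G=\alpha$ on $\Lambda'\cap Q$.

Let $Q_1$ be a cell of level $k$ which contains $z$ and shares a side with $Q$. Let $p$ be the midpoint of this side, so $G(p)=\alpha(p)$. Suppose $\alpha(Q_1)$ is not a cell. Then its interior avoids $\Lambda'$, so some arc in the complement of $\Lambda'$ ends at $G(p)$. Pulling back by $G$ gives an arc in the complement of $\Lambda'$ ending at $p$. Near $p$, this arc lies in a single complementary component which meets $\inte Q$ or $\inte Q_1$. By (F1), the closure of that component does not contain $p$, a contradiction.

So $\alpha(Q_1)$ is a cell, and $\alpha$ is admissible on $\inte(Q\cup Q_1)$. Theorem~\ref{t:mer}~(i) now gives $G=\alpha$ on $\Lambda'\cap Q_1$. By (F4), repeating this step reaches every cell of level $k$ containing $z$. Hence $z\in Z$.
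\end{proof}

\subsection{Conclusion of the proof}

\begin{prop}\label{p:rails}
The map $f$ is affine on every rail.
\end{prop}

\begin{proof}
The idea is that two nearby cells along the rail must have the same blow-up. The resulting relation spreads along the whole rail, and says that $f$ conjugates a very short translation to a translation.

Let $M$ be the number of distinct restrictions in Lemma~\ref{l:finite}. Fix a rail $e$, let $\ell$ be large, and let $Q_i=S_{w_i}(R)$ for $1\leq i\leq r$ be the cells of level $\ell$ along $e$, in order. There are $1\leq i<j\leq M+1$ with $F_{w_i}=F_{w_j}$ on $\Lambda$. Let $v$ be the vector with $Q_j=Q_i+v$, so that $v$ is parallel to $e$ and $0<|v|\leq Mn^{-\ell}$. With $\alpha=\psi_{w_j}^{-1}\circ\psi_{w_i}$ we have
\begin{equation}\label{e:functional}
f(z+v)=\alpha(f(z))
\end{equation}
for all $z\in\Lambda\cap Q_i$.

Let $V=\inte(Q_1\cup\dotsb\cup Q_{r-M})$. Translation by $v$ is admissible on $V$ from $\Lambda$ to itself. So $G(\zeta)=f(f^{-1}(\zeta)+v)$ is admissible on $f(V)$ from $\Lambda'$ to itself, and $\Lambda'\cap f(V)$ is connected. By Lemma~\ref{l:continue}, \eqref{e:functional} holds on $\Lambda\cap V$. By continuity it holds on all of $e$, except perhaps on the final piece of length $Mn^{-\ell}$.

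Let $(n')^a$ be the ratio of $\alpha$. Let $z_0$ be the initial endpoint of $e$, and let $J=\lfloor \diam e/(4|v|)\rfloor$. Iterating \eqref{e:functional} and using quasisymmetry,
\[
(n')^{aJ}=\frac{|f(z_0+2Jv)-f(z_0+Jv)|}{|f(z_0+Jv)-f(z_0)|}\in\big[\eta(1)^{-1},\eta(1)\big].
\]
Since $a$ is an integer and $J\to\infty$ as $\ell\to\infty$, we have $a=0$ for all large $\ell$. Thus $\alpha$ is a translation, say by $b$, and
\[
f(z_0+qv)=f(z_0)+qb
\]
for every integer $q\geq0$ with $q|v|\leq\diam e-Mn^{-\ell}$. So $f$ agrees with an affine map on an $O(n^{-\ell})$-dense subset of $e$. The slopes of these affine maps are bounded because $f(e)$ is bounded. Letting $\ell\to\infty$, we see that $f|_e$ is a uniform limit of affine maps, and so is affine.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} when $m=n$]
By Proposition~\ref{p:rails}, $f(\partial R)$ is a Jordan curve made of four line segments. It is a peripheral circle of $\Lambda'$, so its edges are parallel to the axes. It is therefore a rectangle whose corners are the images of the corners of $R$. Hence $f$ agrees on $\partial R$ with an affine map $L$, and $f=L$ on $\Lambda$ by Lemma~\ref{l:prop}. Both carpets have convex hull $R$, so $L(R)=R$. Every affine bijection of the square is an isometry.
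\end{proof}

\section{Proof of Corollary~\ref{c:class}}

By (F1), two framed carpets defined on the same grid are equal if and only if their digit sets are equal. So for any $p,q$ with $m^p=(m')^q$ and $n^p=(n')^q$, the digit sets in (iii) are related by a symmetry $\sigma$ of the grid if and only if $\Lambda'=\sigma(\Lambda)$. This shows that the choice of $p,q$ does not matter, and that (iii) implies (ii). Clearly (ii) implies (i).

Assume (i). By Theorem~\ref{t:main}, $\Lambda'=\sigma(\Lambda)$ for a symmetry $\sigma$ of the $m\times n$ grid. It remains to find $p$ and $q$, and for this we may replace $\Lambda$ by $\sigma(\Lambda)$ and assume that $\Lambda=\Lambda'$. For each $k$, choose a hole $S_w(P_1)$ with $w\in D^k$. It is also a hole of $\Lambda'$, so it equals $S'_{w'}(P'_i)$ for some word $w'$, of length $k'$ say, and some $i$. Two levels $k_1<k_2$ give the same index $i$. Comparing the widths and heights of these two holes,
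\[
m^{k_2-k_1}=(m')^{k_2'-k_1'}\qquad\text{and}\qquad n^{k_2-k_1}=(n')^{k_2'-k_1'}.
\]
This proves (iii). The final statement of the corollary is the case $\Lambda'=\Lambda$ of Theorem~\ref{t:main}, combined with the first sentence of this proof. \qed

\end{document}
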